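# Explicit Capacity-Achieving Non-Malleable Codes in the Split-State Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheraghchi and Guruswami proved that non-malleable codes of rate approaching $1-\alpha$ exist against every family of $2^{2^{\alpha n}}$ tampering functions. This rate is optimal for split-state tampering whose largest state has $\alpha n$ bits. For these families their construction is probabilistic and takes exponential time. For two states the capacity is $1/2$, and the best explicit rate so far is $1/3$.

We give explicit, polynomial-time, unconditionally secure codes that achieve capacity for every split-state family. With two equal states, block length $n$ and error $\varepsilon$, they encode $n/2-\log^{O(1)}(n/\varepsilon)$ bits. They also achieve rate $1/2-\gamma$ with error $2^{-\Omega(\gamma^2n)}$. Like the random codes, they are strongly non-malleable.

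## 1. Introduction

### 1.1 Setting

Logarithms are binary, and $[\,\cdot\,]$ is the indicator of a statement. We write $X\approx_\varepsilon Y$ if the statistical distance $\operatorname{SD}(X,Y)$ is at most $\varepsilon$.

A *code* consists of a randomized map $\mathsf{Enc}:\{0,1\}^k\to\{0,1\}^n$ and a deterministic map $\mathsf{Dec}:\{0,1\}^n\to\{0,1\}^k\cup\{\bot\}$ such that $\mathsf{Dec}(\mathsf{Enc}(m))=m$ always. Its rate is $k/n$.

Partition the coordinates into $t\ge2$ *states* of lengths $n_1\ge\dots\ge n_t\ge1$. A *split-state tampering* $f=(f_1,\dots,f_t)$ applies an arbitrary function to each state separately. The following definitions are from [DPW10].

- The code is *non-malleable with error $\varepsilon$* if for every such $f$ there is a distribution $\mathcal D_f$ on $\{0,1\}^k\cup\{\bot,\mathsf{same}\}$ with $\mathsf{Dec}(f(\mathsf{Enc}(m)))\approx_\varepsilon\mathsf{copy}(\mathcal D_f,m)$ for every $m$. Here $\mathsf{copy}(\cdot,m)$ replaces $\mathsf{same}$ by $m$.
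- Let $c=\mathsf{Enc}(m)$. Let $\mathsf{Exp}_f(m)$ be $\mathsf{same}$ if $f(c)=c$, and $\mathsf{Dec}(f(c))$ otherwise. The code is *strongly non-malleable with error $\varepsilon$* if $\mathsf{Exp}_f(m)\approx_\varepsilon\mathsf{Exp}_f(\bar m)$ for all $f,m,\bar m$.

The second property implies the first: take $\mathcal D_f$ to be the law of $\mathsf{Exp}_f(0^k)$. Both are preserved if we shorten the message length by padding messages with zeros and truncating decoded messages.

### 1.2 Previous results

**Existence.** The main theorem of Cheraghchi and Guruswami [CG14a, Theorem 3.1] gives, for any tampering family $\mathcal F$, a strongly non-malleable code with
$$k\ge n-\log\log|\mathcal F|-O(\log(n/\varepsilon)).$$
For split-state tampering this reads $k\ge n-n_1-O(\log(n/\varepsilon))$. They also show that the rate $1-n_1/n$ is optimal, and they leave explicit constructions open.

Their Monte Carlo construction, and that of Faust, Mukherjee, Venturi and Wichs [FMVW14], take time polynomial in $\log|\mathcal F|$. For split-state tampering this is exponential in $n_1$.

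**Explicit codes.** For two states, Dziembowski, Kazana and Obremski [DKO13] encoded one bit, and Aggarwal, Dodis and Lovett [ADL14] obtained inverse-polynomial rate. Aggarwal and Obremski [AO20] obtained constant rate with negligible error. The best known results are compared with ours below.

| Two-state code | Rate approached | Error | Explicit |
|---|---|---|---|
| Cheraghchi, Guruswami [CG14a] | $1/2$ | $2^{-\Omega(n)}$ | no |
| Aggarwal, Kanukurthi, Obbattu, Obremski, Sekar [AKOOS22] | $1/3$ | $2^{-n/\operatorname{polylog}n}$ | yes |
| Li [Li23] | a smaller constant | $2^{-\Omega(n)}$ | yes |
| **This paper** | $1/2$ | $2^{-\Omega(n)}$ | yes |

A recent account [Bod26, §1.6] still lists rate $1/2$ as only existential. Rate $1/3$ was obtained earlier for four and three states [KOS17, KOS18]. Rate approaching $1$ is known for one-bit states [CG14b], and for two states with computational security [AAG+16]. To our knowledge, no explicit construction reached the capacity $1-1/t$ for any fixed number $t\ge2$ of equal states.

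### 1.3 New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $t\ge2$, $n_1\ge\dots\ge n_t\ge1$, $n=\sum_i n_i$ and $0<\varepsilon\le1/2$. Put $s=\log(n/\varepsilon)$. For every positive integer
$$k\ \le\ n-n_1-C\min\left\{t^2\sqrt{n_1s},\ \ t^3s^{C}\right\}$$
there is a code with $k$-bit messages and states of lengths $n_1,\dots,n_t$ that is strongly non-malleable with error $\varepsilon$. The encoder and decoder are uniform $\operatorname{poly}(n)$-time algorithms, with no advice and no shared randomness.

**Corollary 2.** Explicit strongly non-malleable codes exist with each of the following parameters.

1. Two equal states and message length $n/2-\log^{O(1)}(n/\varepsilon)$.
2. Two equal states, rate $1/2-\gamma$ and error $2^{-\Omega(\gamma^2n)}$, for any fixed $\gamma>0$ and all large even $n$.
3. Any partition into any number of states of length at most $\alpha n$, rate $1-\alpha-\gamma$ and error $2^{-\Omega(\gamma^5n)}$, for any fixed $\alpha,\gamma>0$ with $\alpha+\gamma<1$ and all large $n$.

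Thus the rate $1-\alpha$ of the Cheraghchi–Guruswami theorem is attained explicitly for all split-state families, with exponentially small error. No code with $\varepsilon\le1/4$ has $k>n-n_1+1$ (Section 7). So for fixed $t$, the message length in Theorem 1 is optimal up to an additive $\log^{O(1)}(n/\varepsilon)$.

The result concerns split-state families only. Our additive loss is larger than the existential $O(\log(n/\varepsilon))$, and we do not impose the optional minimum-distance condition of [CG14a].

### 1.4 Idea of the proof

We split the message into shares $x_1,\dots,x_t$ of nearly optimal length. One entire share, together with short digests of the others, reveals almost nothing. A short tag of the shares is protected by a known two-state code, whose rate does not matter.

The adversary can always discard the tag and supply a new one. The tampered message may then depend on a *long* function of every share, which the secret sharing does not protect against.

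To prevent this, the tag contains the values $h(x_i,x_j)$ of a two-source condenser. If two tampered shares both have substantial entropy, the new value of $h$ is unpredictable and the decoder rejects. Otherwise all tampered shares but one have short descriptions, and secrecy applies.

Lemma 6 formalizes this dichotomy, and we use it twice. The first use, over the randomness protecting the tag, replaces the tag by one independent of the shares. The second, over the randomness of the shares, removes the dependence on the message.

Several ingredients are borrowed:

- Protecting short authentication data by an inner non-malleable code is the usual design of rate compilers [KOS17, AKOOS22].
- Storing an extractor's seed in a different state from its source follows Ball, Guo and Wichs [BGW19].
- Separating heavy from light tampered values appears in [CG14a, FMVW14].

The new elements are the condenser check and its two-level analysis.

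## 2. Tools

We use three published results. The third is needed only for the bound $t^3s^C$.

**Fact A** (Li [Li23, Theorem 1.14]). There is $c>0$ such that, for every sufficiently large $\ell$, there is an explicit polynomial-time non-malleable code with two $\ell$-bit states, message length at least $c\ell$ and error at most $2^{-c\ell}$.

Consequently, for all $q$ and $\varepsilon_0$ there is such a code with $q$-bit messages, error $\varepsilon_0$ and $\ell=O(q+\log(1/\varepsilon_0))$. Replacing the output $\bot$ by $0^q$, we may assume its decoder never outputs $\bot$.

**Fact B** (Kollár, Rónyai, Szabó [KRS96]). Let $a_{ij},b_j$, for $1\le i,j\le d$, be elements of a field, with $a_{ij}\ne a_{ij'}$ whenever $j\ne j'$. Then the system $\prod_{i=1}^d(Y_i-a_{ij})=b_j$, $1\le j\le d$, has at most $d!$ solutions.

**Fact C** (Ben-Aroya, Cohen, Doron, Ta-Shma [BCDT19]). There is a constant $C_1$ such that the following holds whenever $0<\delta\le1/4$ and $\log^{C_1}(w/\delta)\le\lambda\le w$. There is a $\operatorname{poly}(w,\log(1/\delta))$-time function of two $w$-bit strings with $b'\ge\lambda-C_1\log(1/\delta)$ output bits. On any two independent inputs of min-entropy at least $\lambda$, its output is $\delta$-close to having min-entropy at least $b'-C_1\log(1/\delta)$.

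Fields $\mathbb F_{2^v}$ can be constructed in deterministic time $\operatorname{poly}(v)$ [Sho90]. We identify their elements with bit strings.

**Fingerprints.** Cut a string $x$ of at most $w$ bits into blocks $x^{(1)},x^{(2)},\ldots\in\mathbb F_{2^v}$, padding the last with zeros. For $\kappa\in\mathbb F_{2^v}$ put $H_\kappa(x)=\sum_{j\ge1}x^{(j)}\kappa^j$. For distinct $x,x'$ of equal length and any $y$, counting roots gives
$$\Pr_\kappa[H_\kappa(x)+H_\kappa(x')=y]\le w2^{-v}.\tag{1}$$

**Unpredictable functions.** A *subdistribution* is a nonnegative function of total mass at most $1$. Call $h:\{0,1\}^w\times\{0,1\}^w\to\{0,1\}^b$ *$(\lambda,\delta)$-unpredictable* if
$$\sum_{x,y}\mu(x)\nu(y)\,[h(x,y)=\tau]\le\delta$$
for every $\tau$ and all subdistributions $\mu,\nu$ whose point masses are at most $2^{-\lambda}$.

**Lemma 3.** For $0<\delta\le1/4$ there are polynomial-time $(\lambda,\delta)$-unpredictable functions with:

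- (a) $b=\lceil w/d\rceil$ and $\lambda=d\lceil\log(d/\delta)\rceil$, for any integer $2\le d\le 2w$;
- (b) $b=O(\log(1/\delta))$ and $\lambda=\log^{O(1)}(w/\delta)$, provided this $\lambda$ is at most $w$.

*Proof.* (a) Embed $\{0,1\}^w$ in $\mathbb F_{2^{bd}}$. Let $h(x,y)$ be the norm of $x+y$ to $\mathbb F_{2^b}$:
$$h(x,y)=\prod_{i=0}^{d-1}\left(y^{2^{bi}}+x^{2^{bi}}\right).$$
By Fact B, for distinct $x_1,\dots,x_d$ at most $d!$ values of $y$ satisfy $h(x_j,y)=\tau$ for all $j$.

Let $S$ be the sum to be bounded. We count as in the Kővári–Sós–Turán argument. By Hölder's inequality,
$$S^d\le\sum_{x_1,\dots,x_d}\mu(x_1)\cdots\mu(x_d)\ \nu\{y:h(x_j,y)=\tau\text{ for all }j\}.$$
Tuples with a repeated entry contribute at most $\binom d22^{-\lambda}$. The others contribute at most $d!\,2^{-\lambda}$. Hence $S^d\le d^d2^{-\lambda}\le\delta^d$.

(b) Apply Fact C with error $\delta/2$ and $\lambda$ a sufficiently large power of $\log(w/\delta)$. Keep the first $b=\lceil(C_1+1)\log(2/\delta)\rceil$ output bits. Each value then has probability at most $\delta/2+\delta/2$. This also covers subdistributions: since $\lambda\le w$, each of $\mu,\nu$ is dominated by a distribution of min-entropy at least $\lambda$. ∎

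## 3. Wrapping and freezing

In Sections 3–5, fix $w$, $0<\delta\le1/4$ and a $(\lambda,\delta)$-unpredictable $h$ with $b$ output bits. Put
$$v=\lceil\log(w/\delta^2)\rceil.$$

### 3.1 Two seeded maps

Call $e:\mathcal A\times\Sigma\to\mathcal P$ *regular* if, for every seed $\sigma\in\Sigma$, all fibres $\{A:e(A,\sigma)=p\}$ have the same size. Let $U_{p,\sigma}$ be uniform on this fibre, and let $U$ be uniform on $\mathcal A$.

A regular map is *$J$-hiding for a distribution $P$ on $\mathcal P$* if every function $\Lambda$ on $\mathcal A$ with at most $J$ values satisfies
$$\mathbb E_{p,\sigma}\ \operatorname{SD}\big(\Lambda(U_{p,\sigma}),\Lambda(U)\big)\le\delta,\tag{2}$$
where $p\sim P$ and $\sigma$ is uniform and independent of $p$.

We need two standard extractors. The first uses the powering construction of small-bias sets [AGHP92], and the second uses almost-universal hashing [SZ99]. Both are visibly regular, and their fibres can be sampled exactly in polynomial time.

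**Lemma 4 (long output).** Let $r=\lceil\log J\rceil+v$ and $1\le g\le w$. For $A=(A_0,\dots,A_g)\in\mathbb F_{2^r}^{g+1}$ and $\sigma\in\mathbb F_{2^r}$, let
$$e(A,\sigma)=(A_j+\sigma^jA_0)_{j=1}^g.$$
This map is $J$-hiding for the uniform distribution.

*Proof.* The fibres are the lines with direction $(1,\sigma,\dots,\sigma^g)$. Averaging over these lines kills the character $A\mapsto(-1)^{\operatorname{Tr}\langle\eta,A\rangle}$ unless $\sum_j\eta_j\sigma^j=0$, in which case it preserves it. For $\eta\ne0$ the latter has probability at most $g2^{-r}$.

Let $\mu_\xi=\Pr[\Lambda(U)=\xi]$. Parseval's identity for the indicator of $\Lambda^{-1}(\xi)$ gives
$$\mathbb E_{p,\sigma}\big(\Pr[\Lambda(U_{p,\sigma})=\xi]-\mu_\xi\big)^2\le g2^{-r}\mu_\xi.$$
By Cauchy–Schwarz, the left side of (2) is at most $\sum_\xi\sqrt{g2^{-r}\mu_\xi}\le\sqrt{gJ2^{-r}}\le\delta$. ∎

**Lemma 5 (short seed).** Let $u=\ell+v$ and $g=\lceil(\log J+v)/u\rceil$, and assume $g\le w$. For $B=(B_0,\dots,B_g)\in\{0,1\}^\ell\times\mathbb F_{2^u}^g$ and a seed $\rho=(\eta_1,\eta_2,\omega)\in\mathbb F_{2^u}^2\times\{0,1\}^\ell$, let
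$$e(B,\rho)=B_0+\omega+\Big(\text{the first $\ell$ bits of }\ \eta_2\sum_{j=1}^gB_j\eta_1^j\Big).$$
This map is $J$-hiding for every distribution. Moreover, for fixed $p$ and uniform $\rho$, a sample of $U_{p,\rho}$ is uniformly distributed.

*Proof.* Shifting $p$ is the same as shifting $\omega$. This proves the last assertion, and shows that it suffices to prove (2) for uniform $p$.

In that case, let $B$ be uniform. The left side of (2) is the distance of $(\rho,e(B,\rho))$ from uniform conditioned on $\Lambda(B)$, averaged over $\Lambda(B)$.

Two distinct inputs collide with probability at most $2^{-\ell}+g2^{-u}$. Indeed, they never collide if they differ only in $B_0$. Otherwise their polynomials differ at $\eta_1$ except with probability $g2^{-u}$, and multiplication by $\eta_2$ then makes the difference uniform.

Condition on $\Lambda(B)=\xi$, an event of probability $\mu_\xi$. The collision probability of $e(B,\rho)$, averaged over $\rho$, is at most $2^{-\ell}(1+g2^{-v}+2^{-gu}/\mu_\xi)$. By Cauchy–Schwarz, the conditional distance is at most $\frac12\sqrt{g2^{-v}+2^{-gu}/\mu_\xi}$. By concavity, its average is at most $\frac12\sqrt{g2^{-v}+J2^{-gu}}\le\delta$. ∎

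The seed length in Lemma 5 is $3\ell+2v$. It is important that this does not depend on $J$.

### 3.2 The freezing lemma

Let $e_i:\mathcal A_i\times\Sigma_i\to\mathcal P_i$, for $1\le i\le t$, be regular maps, where $t\ge2$ and indices are cyclic. Define $\mathsf{Wrap}(p_1,\dots,p_t)$ as follows. Choose independent uniform seeds $\sigma_i$, then independently choose $A_i\sim U_{p_i,\sigma_i}$. Output $(Y_1,\dots,Y_t)$, where
$$Y_i=(A_i,\sigma_{i+1})\in\mathcal Y_i:=\mathcal A_i\times\Sigma_{i+1}.$$
The inverse operation $\mathsf{Unwrap}(Y)=(e_i(A_i,\sigma_i))_i$ is defined on all of $\prod_i\mathcal Y_i$. A *box* is a set $\prod_iR_i$ with $R_i\subseteq\mathcal Y_i$. Put
$$J(Q,M)=3QM2^\lambda/\delta.$$

**Lemma 6 (freezing).** Suppose we are given:

- functions $F_i:\mathcal Y_i\to\{0,1\}^w$;
- functions $G_i$ on $\mathcal Y_i$, each with at most $Q$ values;
- functions $\tau_{ij}:\prod_l\mathcal Y_l\to\{0,1\}^b$ for $i<j$, all constant on each part of some partition into at most $M$ boxes.

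Then there is a random tuple $T=(\Phi_1,\dots,\Phi_t,\mathrm{Free})$, consisting of functions $\Phi_i:\mathcal P_i\to\mathcal Y_i$ and a set $\mathrm{Free}\subseteq\{1,\dots,t\}$, with the following properties.

**(i)** For every outcome of $T$, each $G_i\circ\Phi_i$ is constant, and $F_i\circ\Phi_i$ is constant for each $i\notin\mathrm{Free}$.

For (ii) and (iii), let $(W,p)$ be any random pair independent of $T$ such that each $e_i$ is $J(Q,M)$-hiding for the law of $p_i$. Put $\tilde Y=(\Phi_i(p_i))_i$.

**(ii)** $(W,\mathsf{Wrap}(p))\approx_{t\delta}(W,\tilde Y)$.

**(iii)** For each $i<j$,
$$\Pr\big[i,j\in\mathrm{Free}\ \text{ and }\ h(F_i(\tilde Y_i),F_j(\tilde Y_j))=\tau_{ij}(\tilde Y)\big]\le2\delta.$$

The coordinates of $p$ may be arbitrarily correlated, and the law of $T$ does not depend on that of $(W,p)$.

*Proof.* Put $\theta=\delta2^{-\lambda}/M$. For each $i$ and each value of $\sigma_{i+1}$, partition $\{0,1\}^w$ into cells using the law of $F_i(U,\sigma_{i+1})$, where $U$ is uniform on $\mathcal A_i$.

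Each point of mass greater than $\theta/2$ forms a *heavy* cell by itself. Group the remaining points greedily into *light* cells of mass at most $\theta$, all but at most one of which have mass greater than $\theta/2$. There are at most $2/\theta+1\le3/\theta$ cells.

Define the *label* of $A\in\mathcal A_i$ as
$$\Lambda_i(A)=\big(\text{the cell of }F_i(A,\sigma_{i+1}),\ G_i(A,\sigma_{i+1})\big).$$
The function $\Lambda_i$ has at most $J(Q,M)$ values. It depends on $\sigma_{i+1}$ but not on $\sigma_i$.

To sample $T$, choose uniform seeds $\sigma=(\sigma_1,\dots,\sigma_t)$. Then do the following independently for each $i$.

1. Draw a label $\xi_i$ from the law of $\Lambda_i(U)$. Put $i$ in $\mathrm{Free}$ if its cell is light.
2. For each $p_i\in\mathcal P_i$, set $\Phi_i(p_i)=(A,\sigma_{i+1})$, with $A$ uniform subject to $\Lambda_i(A)=\xi_i$ and $e_i(A,\sigma_i)=p_i$. If no such $A$ exists, use the first $A$ with label $\xi_i$.

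(i) All values of $\Phi_i$ have the same label, and heavy cells are singletons.

(ii) Condition on $(W,p,\sigma)$. In both experiments the $t$ coordinates are now independent. The $i$th coordinate of $\mathsf{Wrap}(p)$ can be generated by drawing a label from $\Lambda_i(U_{p_i,\sigma_i})$ and then applying step 2. The coordinate $\tilde Y_i$ is generated in the same way from a label drawn from $\Lambda_i(U)$.

The distance is therefore at most
$$\sum_i\mathbb E\operatorname{SD}\big(\Lambda_i(U_{p_i,\sigma_i}),\Lambda_i(U)\big).$$
Since $\sigma_{i+1}$ is independent of $(p_i,\sigma_i)$, each term is at most $\delta$ by (2).

(iii) Condition on $(p,\sigma)$. The pairs $([i\in\mathrm{Free}],\tilde Y_i)$ are independent. For every $x$,
$$\Pr[i\in\mathrm{Free},\ F_i(\tilde Y_i)=x]\le\theta,$$
because this event requires the cell of $x$ to be light and to be the cell drawn in step 1.

The boxes of probability less than $\delta/M$ have total probability at most $\delta$. Condition on $\tilde Y$ lying in any other box. The pairs remain independent, $\tau_{ij}$ is constant, and the displayed probabilities are now at most $\theta M/\delta=2^{-\lambda}$. By unpredictability of $h$, the event in (iii) has conditional probability at most $\delta$. ∎

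## 4. Revealing one state of the inner code

We need the inner code to remain secure when one original state is revealed, a property called augmented non-malleability in [AAG+16]. The version we need holds for every two-state code of sufficiently small error.

**Lemma 7.** Let $(E_0,D_0)$ be a two-state non-malleable code with error $\varepsilon_0<1/2$ and a message set $\mathcal Z$ of size $K\ge3$. Suppose $D_0$ never outputs $\bot$. Fix a tampering $(\psi_1,\psi_2)$ and $i\in\{1,2\}$.

For a message $z$, let $(a_1,a_2)=E_0(z)$ and $z'=D_0(\psi_1(a_1),\psi_2(a_2))$. Let $z^*=\mathsf{same}$ if $z'=z$, and $z^*=z'$ otherwise. Put $\mathsf{View}(z)=(a_i,z^*)$.

If $Z$ and $Z^\circ$ are random messages whose point probabilities are at most $\delta$, then
$$\operatorname{SD}(\mathsf{View}(Z),\mathsf{View}(Z^\circ))\le16K\varepsilon_0+2\delta.$$

*Proof.* By symmetry take $i=1$. Fix messages $z_0\ne z_1$. For a function $\chi(a_1,a_2)$, write
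$$\partial\chi=|\mathbb E\chi(E_0(z_0))-\mathbb E\chi(E_0(z_1))|.$$
Fix $\zeta\in\mathcal Z\setminus\{z_0,z_1\}$ and put $I(y,y')=[D_0(y,y')=\zeta]$. For every tampering $(f_1,f_2)$,
$$\partial\,I(f_1(a_1),f_2(a_2))\le2\varepsilon_0,\tag{3}$$
since both expectations are within $\varepsilon_0$ of $\mathcal D_{(f_1,f_2)}(\zeta)$.

We claim there are $y_0,y_1,y_0',y_1'$ for which the integer
$$c=I(y_1,y_1')-I(y_1,y_0')-I(y_0,y_1')+I(y_0,y_0')$$
is nonzero. Otherwise $I$ is a function of its first argument plus a function of its second. As $I$ takes only two values, it then depends on only one argument, say the first.

In that case, choose $\bar\zeta\ne\zeta$, a codeword $(\bar y,\bar y')$ of $\bar\zeta$, and $y$ with $I(y,\cdot)\equiv1$. Tamper by overwriting the second state with $\bar y'$. Replace the first state $a_1$ by $\bar y$ if $I(a_1,\cdot)\equiv1$, and by $y$ otherwise. This swaps the messages $\zeta$ and $\bar\zeta$ with certainty. Its simulating distribution must give each of them mass at least $1-\varepsilon_0>1/2$, which is impossible. The claim follows.

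For any $\{0,1\}$-valued functions $\phi=\phi(a_1)$ and $\phi'=\phi'(a_2)$,
$$c\,\phi\phi'=I(y_\phi,y'_{\phi'})-I(y_\phi,y_0')-I(y_0,y'_{\phi'})+I(y_0,y_0').$$
Applying (3) to the first three terms gives
$$\partial(\phi\phi')\le6\varepsilon_0.\tag{4}$$
Next let $f_1(a)=\psi_1(a)$ if $\phi(a)=1$, and $f_1(a)=y_0$ otherwise. Then
$$\phi(a_1)[z'=\zeta]=I(f_1(a_1),\psi_2(a_2))-(1-\phi(a_1))\,I(y_0,\psi_2(a_2)).$$
By (3) and (4), for every $\zeta\notin\{z_0,z_1\}$,
$$\partial\big(\phi(a_1)[z'=\zeta]\big)\le8\varepsilon_0.\tag{5}$$

The indicator of any event about $(a_1,z^*)$ has the form
$$\phi_{\mathsf{same}}(a_1)+\sum_{\zeta\in\mathcal Z}\big(\phi_\zeta(a_1)-\phi_{\mathsf{same}}(a_1)\big)[z^*=\zeta]$$
with $\{0,1\}$-valued functions $\phi_{\mathsf{same}},\phi_\zeta$. Compare its expectations under $z_0$ and $z_1$, writing $\mathcal D=\mathcal D_{(\psi_1,\psi_2)}$.

- The first term contributes at most $6\varepsilon_0$, by (4).
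- Each term with $\zeta\notin\{z_0,z_1\}$ contributes at most $16\varepsilon_0$, by (5).
- The term $\zeta=z_0$ vanishes under $z_0$. Under $z_1$ its expectation has absolute value at most $\mathcal D(z_0)+\varepsilon_0$. The term $\zeta=z_1$ is symmetric.

Hence
$$\operatorname{SD}(\mathsf{View}(z_0),\mathsf{View}(z_1))\le16K\varepsilon_0+\mathcal D(z_0)+\mathcal D(z_1).$$
This also holds trivially when $z_0=z_1$. Average over $z_0\sim Z$ and $z_1\sim Z^\circ$, using $\mathbb E\mathcal D(Z)\le\delta$ and $\mathbb E\mathcal D(Z^\circ)\le\delta$. ∎

## 5. The code

**Proposition 8.** There is an absolute constant $C_0$ with the following property. Let $t\ge2$ and
$$\Delta=C_0\big(t^2b+t\log(w/\delta)+\lambda\big),$$
and suppose $w\ge n_1\ge\dots\ge n_t>\Delta$. Then there is a non-malleable code with these state lengths, error $5t^2\delta$, and message length at least $\sum_{i\ge2}(n_i-\Delta)$. It runs in polynomial time given $h$, and it satisfies:

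- **(P1)** The law of each single state does not depend on the message.
- **(P2)** Each state has a value $\dagger$ that forces the decoder to output $\bot$.

### 5.1 Parameters

Make the following choices in order.

1. **Tag length.** Let $q=(t+1)v+\binom t2b$.
2. **Inner code.** Take $(E_0,D_0)$ from Fact A with $q$-bit messages and error $\varepsilon_0=\delta2^{-q}/16$, with $D_0$ never outputting $\bot$. Its states have $\ell=O(q)$ bits.
3. **Inner wrapping.** Let $\ell_1=3\ell+2v$. Let $\mathsf{Wrap}_{\rm in}$ use two copies of the map in Lemma 5, with $J=J(2^{\ell_1+1},2^{2\ell_1+2\ell})$. Its seeds have $\ell_1$ bits, and each of its two outputs has $\ell_2=O(q+\lambda)$ bits.
4. **Outer wrapping.** Let $\mathsf{Wrap}_{\rm out}$ use $t$ maps from Lemma 4, with $J=J(2^{\ell_2+1},2^{2\ell_2})$. Thus $\ell_2<r=O(q+\lambda)$. The $i$th map has $g=g_i:=\lfloor n_i/r\rfloor-3$.

Choose $C_0$ so that $4r\le\Delta$. Then $1\le g_i\le w$, and the parameter $g$ of Lemma 5 is at most $\ell_2\le w$. So both lemmas apply.

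The $i$th output of $\mathsf{Wrap}_{\rm out}$ has $(g_i+2)r\le n_i-r<n_i-\ell_2$ bits. A message is a tuple $m=(m_2,\dots,m_t)$ with $m_i\in\mathbb F_{2^r}^{g_i}$. Its length is $\sum_{i\ge2}g_ir\ge\sum_{i\ge2}(n_i-4r)$, as required.

### 5.2 Encoding and decoding

For a tuple $x=(x_1,\dots,x_t)$ and $\kappa\in\mathbb F_{2^v}$, define the $q$-bit string
$$\mathsf{Tag}_\kappa(x)=\Big(\kappa,\ (H_\kappa(x_i))_i,\ (h(x_i,x_j))_{i<j}\Big).$$
Strings are padded with zeros to $w$ bits where needed. Call $z$ *valid for $x$* if $z=\mathsf{Tag}_\kappa(x)$, where $\kappa$ is the first component of $z$.

**Encoding $m$.**

1. Choose $p_1\in\mathbb F_{2^r}^{g_1}$ uniformly. For $i\ge2$, let $p_i$ be $m_i$ plus the first $g_i$ coordinates of $p_1$.
2. Let $Y=\mathsf{Wrap}_{\rm out}(p)$. Obtain $x_i$ by padding $Y_i$ with zeros, to $n_i-\ell_2$ bits if $i\le2$ and to $n_i$ bits otherwise.
3. Choose $\kappa$ uniformly and let $z=\mathsf{Tag}_\kappa(x)$.
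4. Let $L=(L_1,L_2)=\mathsf{Wrap}_{\rm in}(E_0(z))$.
5. Output the states $(x_1,L_1),\ (x_2,L_2),\ x_3,\dots,x_t$.

Define $\mathsf{Rec}(x)=\bot$ if any padding bit from step 2 is nonzero. Otherwise $\mathsf{Rec}(x)$ unwraps $Y$ to get $p$ and inverts step 1 to get a message.

**Decoding $(x',L')$.** Compute $z'=D_0(\mathsf{Unwrap}_{\rm in}(L'))$. Output $\mathsf{Rec}(x')$ if $z'$ is valid for $x'$, and $\bot$ otherwise.

Correctness and efficiency are immediate. Every state has a padding bit, which gives (P2).

For every message, each $p_i$ is uniform. By regularity, each $Y_i$ is then uniform. By the last assertion of Lemma 5,
$$\text{each single $L_i$ is uniform and independent of $(x,z)$.}\tag{6}$$
This gives (P1).

### 5.3 Non-malleability

Fix a tampering $f$. For arbitrary strings $x,z,L$ of the appropriate lengths, let $(x',L')$ be the result of applying $f$ to the states formed from $(x,L)$. Let $z'=D_0(\mathsf{Unwrap}_{\rm in}(L'))$, and define
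$$V(x,z,L)=\begin{cases}\mathsf{same}&\text{if }z'=z\text{ and }x'=x,\\ \mathsf{Rec}(x')&\text{if }z'\ne z\text{ and }z'\text{ is valid for }x',\\ \bot&\text{otherwise.}\end{cases}$$

**Claim A.** For $(x,z,L)$ generated by encoding $m$, the tampered codeword decodes to $\mathsf{copy}(V(x,z,L),m)$ except with probability $t\delta$.

*Proof.* The two can differ only if $z'=z$, $x'\ne x$ and $z$ is valid for $x'$. Then some $i$ has $x_i'\ne x_i$ and $H_\kappa(x_i')=H_\kappa(x_i)$.

Given $x$, the string $x_i'$ is a function of $L_i$ if $i\le2$, and is fixed otherwise. By (6) it is independent of $\kappa$. Apply (1) and a union bound over $i$. ∎

**Claim B (replacing the tag).** Fix $x$. Let $Z=\mathsf{Tag}_\kappa(x)$ with $\kappa$ uniform, and let $Z^\circ$ be uniform on $\{0,1\}^q$. Then
$$V\big(x,Z,\mathsf{Wrap}_{\rm in}(E_0(Z))\big)\approx_{11\delta}V\big(x,Z^\circ,\mathsf{Wrap}_{\rm in}(E_0(Z^\circ))\big).$$

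*Proof.* Since $x$ is fixed, $(x_i',L_i')$ is a function of $L_i$ for $i\le2$, and $x_i'$ is fixed for $i\ge3$. Write $L_1'=(B_1',\rho_2')$ and $L_2'=(B_2',\rho_1')$. Put $a_i'=e(B_i',\rho_i')$, so that $z'=D_0(a_1',a_2')$.

Apply Lemma 6 to the two-party wrapping $\mathsf{Wrap}_{\rm in}$ with
$$F_i(L_i)=x_i',\qquad G_i(L_i)=\big([x_i'=x_i],\ \text{the seed stored in }L_i'\big).$$
Let $\tau_{12}$ be the component of $z'$ that should equal $h(x_1',x_2')$.

We may take $Q=2^{\ell_1+1}$. Prescribing values for $(\rho_1',\rho_2',a_1',a_2')$ imposes a condition on $L_1$ alone and a condition on $L_2$ alone, so it defines a box. It also determines $z'$. So we may take $M=2^{2\ell_1+2\ell}$. These are the parameters for which the inner maps are hiding, for every distribution.

Let $T$ be the resulting random tuple. It is the same for both experiments. Make two changes to each experiment.

- Replace $L$ by $(\Phi_1(a_1),\Phi_2(a_2))$, where $(a_1,a_2)$ is the output of $E_0$. By (ii), with $W$ the encoded tag, this costs $2\delta$.
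- Output $\bot$ whenever $z'\ne z$ and $\mathrm{Free}=\{1,2\}$. This matters only if $z'$ is valid for $x'$, so by (iii) it costs $2\delta$.

Now fix $T$. By (i), both tampered seeds and all bits $[x_i'=x_i]$ are fixed. Hence $a_i'=\psi_i(a_i)$ for functions $\psi_1,\psi_2$ determined by $T$.

If $|\mathrm{Free}|\le1$, choose $i\in\{1,2\}$ with $\mathrm{Free}\subseteq\{i\}$. Otherwise let $i=1$. In both experiments, the modified output is the same function of the view $(a_i,z^*)$ of Lemma 7:

- If $z^*=\mathsf{same}$, the output is determined by the fixed equality bits.
- If $z^*\ne\mathsf{same}$ and $|\mathrm{Free}|=2$, the output is $\bot$.
- Otherwise $z'=z^*$, and by (i) the whole tuple $x'$ is a function of $a_i$.

Both $Z$ and $Z^\circ$ have point probabilities at most $2^{-v}\le\delta$. By Lemma 7, the modified outputs are within distance $16\cdot2^q\varepsilon_0+2\delta=3\delta$. Averaging over $T$ and undoing the changes gives $3\delta+2\cdot4\delta=11\delta$. ∎

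**Claim C (removing the message).** Fix arbitrary $z$ and $L$. There is a distribution $\mathcal D_{z,L}$ such that, for every $m$ and for $x$ generated from $m$ by encoding steps 1–2,
$$V(x,z,L)\approx_{t^2\delta}\mathcal D_{z,L}.$$

*Proof.* Since $L$ is fixed, the $i$th tampered state is a function of $Y_i$. Apply Lemma 6 to $\mathsf{Wrap}_{\rm out}$ with
$$F_i(Y_i)=x_i',\qquad G_i(Y_i)=\big([x_i'=x_i],\ L_i'\big),$$
where $L_i'$ is empty for $i\ge3$. Let $\tau_{ij}$ be the component of $z'$ that should equal $h(x_i',x_j')$.

We may take $Q=2^{\ell_2+1}$. Prescribing $(L_1',L_2')$ defines a box and determines $z'$, so we may take $M=2^{2\ell_2}$. Each $p_i$ is uniform, so Lemma 4 supplies the hiding hypothesis. The law of the resulting tuple $T$ does not depend on $m$.

Make two changes to the experiment.

- Replace $Y$ by $(\Phi_i(p_i))_i$, and form $x$ from this tuple. By (ii), this costs $t\delta$.
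- Output $\bot$ whenever $z'\ne z$ and $|\mathrm{Free}|\ge2$. By (iii) and a union bound over pairs, this costs $t(t-1)\delta$.

Fix $T$. By (i), $z'$ and all bits $[x_i'=x_i]$ are fixed. If $z'=z$ or $|\mathrm{Free}|\ge2$, the modified output is therefore constant.

Otherwise $\mathrm{Free}\subseteq\{i\}$ for some $i$. Then $x'$, and hence the output, is a function of $p_i$ alone. The variable $p_i$ is uniform and independent of $T$ for every $m$.

So the law of the modified output does not depend on $m$. Call it $\mathcal D_{z,L}$. ∎

Let $\mathcal D_f$ be the average of $\mathcal D_{z,L}$ over uniform $z$ and $L=\mathsf{Wrap}_{\rm in}(E_0(z))$.

Claim A replaces the decoder's output by $\mathsf{copy}(V,m)$. Claim B, averaged over $x$, replaces the real pair $(z,L)$ by such a uniformly generated pair, independent of $x$. Claim C then applies to each value of that pair. For every $m$ we obtain
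$$\operatorname{SD}\big(\mathsf{Dec}(f(\mathsf{Enc}(m))),\ \mathsf{copy}(\mathcal D_f,m)\big)\le(t+11+t^2)\delta\le5t^2\delta.$$
This proves Proposition 8. ∎

## 6. Strong non-malleability

**Lemma 9.** Let $(E,D)$ be a $t$-state non-malleable code with error $\varepsilon_1$, message length $k+2v_0$, states of at most $w$ bits, and properties (P1) and (P2). Adding $v_0$ bits to each state yields, with polynomial overhead in time, a strongly non-malleable code with $k$-bit messages and error
$$2tw2^{-v_0}+2^{2v_0+1}\varepsilon_1.$$

*Proof.* For $\kappa=(\kappa_1,\kappa_2)\in\mathbb F_{2^{v_0}}^2$, put $\mathsf{MAC}_\kappa(y)=H_{\kappa_1}(y)+\kappa_2$.

To encode $m$, choose $\kappa$ uniformly, let $c=E(m,\kappa)$, and output the states $(c_i,\mathsf{MAC}_\kappa(c_i))$. To decode, compute $D(c')=(m',\kappa')$. Output $m'$ if every state verifies under $\kappa'$. Output $\bot$ if some state does not, or if $D$ outputs $\bot$.

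Fix a tampering $f$. By (P1), $c_i$ is independent of $\kappa$. Hence $\kappa_1$ is uniform given the $i$th state $(c_i,\mathsf{MAC}_\kappa(c_i))$. By (1), the probability that $f_i$ changes this state into one that verifies under $\kappa$ is at most $w2^{-v_0}$. A change to the MAC value alone never verifies.

Modify $\mathsf{Exp}_f(m)$ to output $\bot$ whenever the codeword changes and $\kappa'=\kappa$. This costs at most $tw2^{-v_0}$.

Now fix $\kappa$. Each of the following events in the modified experiment has probabilities within $2\varepsilon_1$ of each other for any two messages.

*The output is $\mathsf{same}$.* Tamper with $(E,D)$ by keeping $c_i$ if $f_i$ fixes $(c_i,\mathsf{MAC}_\kappa(c_i))$, and writing $\dagger$ otherwise. The event occurs exactly when $D$ does not output $\bot$. Its probability is within $\varepsilon_1$ of a number independent of $m$.

*The output lies in a given set $S\subseteq\{0,1\}^k$, and $\kappa'$ equals a given $\kappa^*\ne\kappa$.* Tamper with $(E,D)$ by computing $f_i(c_i,\mathsf{MAC}_\kappa(c_i))$. Write its first component if it verifies under $\kappa^*$, and $\dagger$ otherwise. The event occurs exactly when $D$ outputs an element of $S\times\{\kappa^*\}$. This set does not contain $(m,\kappa)$, so again the probability is within $\varepsilon_1$ of a number independent of $m$.

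Any event about the output that excludes $\bot$ is a disjoint union of at most $2^{2v_0}$ such events. The remaining events are their complements. So the modified experiments for two messages are within distance $2^{2v_0+1}\varepsilon_1$. Average over $\kappa$ and undo the two modifications. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Set
$$w=n_1,\qquad v_0=\lceil\log(4tw/\varepsilon)\rceil,\qquad\varepsilon_1=\varepsilon2^{-2v_0-2}.$$
Let $\delta$ be the largest power of two with $5t^2\delta\le\varepsilon_1$. Since $t\le n$, both $v_0$ and $\log(w/\delta)$ are $O(s)$. The error in Lemma 9 is at most $\varepsilon$.

Given a $(\lambda,\delta)$-unpredictable $h$, let $\Delta$ be as in Proposition 8. Fill every state with $n_i\le\Delta+v_0$ with zeros, and have the decoder reject if such a state is nonzero. A tampering either leaves all these states unchanged or causes rejection for every message. So they do not affect strong non-malleability.

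On the remaining states, apply Proposition 8 with lengths $n_i-v_0$, followed by Lemma 9. Using fewer states only improves the bounds. The message length is at least
$$\sum_{i\ge2}(n_i-v_0-\Delta)-2v_0\ \ge\ n-n_1-O(t^3b+t^2s+t\lambda).\tag{7}$$
Here the discarded states contribute nonpositive terms. If the left side is positive, at least two states remain, as the construction requires.

*First bound.* We may assume $t^2\sqrt{n_1s}<n\le tn_1$, since otherwise this bound asserts nothing. Thus $t<\sqrt{n_1/s}$. Use Lemma 3(a) with $d=\lceil t\sqrt{n_1/s}\,\rceil\le2n_1$. Then
$$b=O(\sqrt{n_1s}/t),\qquad\lambda=O(ds)=O(t\sqrt{n_1s}),\qquad s\le\sqrt{n_1s}.$$
The loss in (7) is $O(t^2\sqrt{n_1s})$.

*Second bound.* Use Lemma 3(b), with $b=O(s)$ and $\lambda=s^{O(1)}$. The loss in (7) is at most $Ct^3s^C$ for large $C$. If $\lambda>w$, this quantity exceeds $n$ and there is nothing to prove.

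Whenever the theorem allows a positive $k$, we have $s\le n$. So all components run in time $\operatorname{poly}(n)$. ∎

**Proof of Corollary 2.** Parts 1 and 2 are the two bounds of Theorem 1 with $t=2$.

For part 3, let $\beta=\max\{\alpha,\gamma/2\}<1$. Repeatedly merge two states whose total length is at most $\beta n$. Merging only enlarges the tampering family. At the end, at most one state has length at most $\beta n/2$, so $2\le t\le3/\beta$.

The loss in Theorem 1 is then at most $9C\beta^{-3/2}\sqrt{ns}$. This is at most $\gamma n/3$ when $s\le c\gamma^5n$, for a small absolute constant $c>0$. For large $n$ the rate is therefore at least $1-\beta-\gamma/2\ge1-\alpha-\gamma$, with $\varepsilon=n2^{-c\gamma^5n}$. ∎

**Optimality.** The converse for the rate is due to [CG14a]. For completeness, the standard secret-sharing argument gives $k\le n-n_1+1$ whenever $\varepsilon\le1/4$.

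If the decoder ignores the first state, then $k\le n-n_1$. Otherwise there are values $y_0,y_1$ of the first state and a value $y$ of the other states with $\mathsf{Dec}(y_0,y)\ne\mathsf{Dec}(y_1,y)=:\zeta$.

For any set $S$, tamper by replacing the first state $c_1$ with $y_{[c_1\in S]}$ and the other states with $y$. The output is $\zeta$ exactly when $c_1\in S$. Hence the laws $\mu_m$ of the first state, for $m\ne\zeta$, are pairwise within distance $2\varepsilon\le1/2$.

Fix one of these laws. It gives mass at least $1/2$ to the support of every $\mu_m$ with $m\ne\zeta$. By correctness, each value of the first state lies in at most $2^{n-n_1}$ of these supports. Thus $(2^k-1)/2\le2^{n-n_1}$, which gives $k\le n-n_1+1$.
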